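\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}

\title[Periodic Points are Topological]{Periodic Points are Topological: Continuous Point Markings in Genus Two, Hilbert Modular Surfaces, and the Birman Exact Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
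We remove the equivariance hypothesis from Apisa's classification of periodic points in genus two. Over any finite cover of the orbit closure of a primitive non-Veech genus two translation surface, every continuous choice of a point is homotopic to a zero, a Weierstrass point, or a golden point. In every genus, a continuous choice of a point over an orbit closure other than a closed orbit is homotopic to a zero or a periodic point. Closed orbits must be excluded. As corollaries, we describe the continuous sections over covers of Hilbert modular surfaces and show that the Birman exact sequence does not virtually split in genus three.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The closure of a $\GL^+(2,\R)$ orbit of translation surfaces is an immersed orbifold, by Eskin-Mirzakhani~\cite{EM} and Eskin-Mirzakhani-Mohammadi~\cite{EMM}, and a quasiprojective variety, by Filip~\cite{Fil}. A nonsingular point on a translation surface is called periodic if marking it leaves the dimension of the orbit closure unchanged. A surface is called Veech if its orbit is closed, and primitive if it is not a translation cover of a surface of smaller genus.

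In genus two the orbit closures were found by McMullen~\cite{McM07}, and their periodic points are known as well. Building on M\"oller's result for Veech surfaces~\cite{Mol}, Apisa~\cite[Theorem 1]{Api17} proved that a periodic point on a primitive genus two surface is either a Weierstrass point or one of the two golden points on the golden eigenform locus $\Omega E_5\cap\mathcal H(1,1)$. The golden points were found by Wright and shown to be periodic by Kumar-Mukamel~\cite{KM}. Periodic points have also been classified over strata by Apisa~\cite{Api20} and Apisa-Wright~\cite{AW}, on regular polygons by Apisa-Saavedra-Zhang~\cite{ASZ}, and on Prym eigenforms with one zero by Freedman~\cite{Fre}.

All of these theorems concern choices of a point that are equivariant under $\GL^+(2,\R)$. We will show that, except over closed orbits, continuity is enough.

Let $(X,\omega;P)$ be a translation surface of genus at least two with a finite, possibly empty, set $P$ of nonsingular marked points. Let $\M$ be its orbit closure, which we identify with its normalization. A \emph{base over $\M$} is a connected manifold $B$ that is a finite unramified orbifold cover of $\M$, or of the complement in $\M$ of finitely many smaller orbit closures. Each $b\in B$ determines a surface $(X_b,\omega_b;P_b)$, and a \emph{section} is a choice of a point $s(b)\in X_b-P_b$ for each $b$. Homotopies are always through continuous sections. Unless marked points are mentioned, $P$ is empty. Our main result is the following.

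\begin{theorem}\label{T1}
Let $\M$ be the orbit closure of a primitive genus two translation surface that is not Veech, and let $B$ be a base over $\M$. Every continuous section over $B$ is homotopic to one that marks a zero, a Weierstrass point, or a golden point. The last case occurs only if $\M$ is the golden eigenform locus.
\end{theorem}

Every periodic point is marked by a holomorphic section over some base, and distinct holomorphic sections are not homotopic. So for these orbit closures Theorem~\ref{T1} contains Apisa's theorem, which we use in the last step of the proof. Veech surfaces cannot be allowed: their orbits have bases with infinitely many homotopy classes of sections (Proposition~\ref{P:Veech}).

The passage from continuous to equivariant sections works in every genus and in the presence of marked points. Call a section \emph{cuspidal} if it can be homotoped into the standard cusp neighborhoods of the punctures of the fibers. When $P$ is empty no section is cuspidal.

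\begin{theorem}\label{T2}
Suppose that the orbit of $(X,\omega;P)$ is not closed and let $B$ be a base over its closure. Every continuous section over $B$ that is not cuspidal is homotopic to exactly one holomorphic section. This section is equivariant. On each surface with dense orbit it marks a zero or a point whose addition leaves the dimension of the orbit closure unchanged.

In particular, if $P$ is empty then every continuous section is homotopic to one that marks a zero or a periodic point.
\end{theorem}

For unmarked surfaces, homotopy classes of sections correspond to lifts of the monodromy $\pi_1(B)\to\Mod_g$ to $\Mod_{g,1}$, up to conjugation by the surface group. The periodic points of a non-Veech surface are therefore determined by the monodromy representations of the bases over its orbit closure. We do not classify any new periodic points in higher genus, but Theorem~\ref{T2} applies to any such classification. For instance, with~\cite{Api20} it shows that every continuous section over a nonhyperelliptic component of a stratum is homotopic to a zero.

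In genus two we obtain the following version of Theorem~\ref{T1} with marked points. It applies to Veech surfaces too, once a nonperiodic point has been marked.

\begin{coro}\label{C1}
Suppose that $(X,\omega)$ is a primitive genus two translation surface and that the orbit of $(X,\omega;P)$ is not closed. A continuous section over a base over its orbit closure is either cuspidal or homotopic to one that marks a zero, a Weierstrass point, a golden point, or the image of a point of $P$ under the hyperelliptic involution.
\end{coro}

These results are deduced in Section~\ref{S:orbit} from a statement about arbitrary families. The \emph{variation} of a holomorphic family of Riemann surfaces of genus $g$ with $n$ punctures is the generic rank of its map to the moduli space $\M_{g,n}$.

\begin{theorem}\label{T3}
Consider a holomorphic family of finite type hyperbolic Riemann surfaces over a smooth connected quasiprojective variety. If the variation is at least two, then every continuous section that is not cuspidal is homotopic to exactly one holomorphic section.
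\end{theorem}

\noindent The analytic input to Theorem~\ref{T3} is the holomorphic rigidity theorem of Daskalopoulos-Mese~\cite{DM} for harmonic maps to Teichm\"uller space, which builds on work of Siu~\cite{Siu}, Schumacher, and Jost-Yau. That theorem needs an equivariant map of finite energy and a lower bound on the rank of the harmonic map. An arbitrary continuous section comes with neither. In Section~\ref{S:infinity} we use the Hodge index theorem to show that a section cannot create pseudo-Anosov monodromy around a divisor at infinity. In Section~\ref{S:straighten} we deduce that a finite energy map exists, and we bound the rank by integrating the square of the Weil-Petersson form.

Our first application is to Hilbert modular surfaces. It extends \cite[Theorem 3]{Api17} from holomorphic to continuous sections. For a nonsquare discriminant $D$, let $E_D$ be the orbifold of genus two curves whose Jacobians are equipped with real multiplication by the order of discriminant $D$.

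\begin{coro}\label{C2}
Let $B$ be a connected manifold that finitely covers $E_D$. If $D\ne5$, every continuous section of the universal curve over $B$ is homotopic to one that marks a Weierstrass point or a zero of an eigenform.
\end{coro}

\begin{proof}[Proof of Corollary~\ref{C2} given Theorem~\ref{T3}]
The variation is two, so the section is homotopic to a holomorphic one. These are described by \cite[Theorem 3]{Api17}.
\end{proof}

Our second application is to the Birman exact sequence.

\begin{coro}\label{C3}
If $g\ge3$, then no finite index subgroup of $\Mod_g$ lifts to $\Mod_{g,1}$.
\end{coro}

\begin{proof}[Proof of Corollary~\ref{C3} given Theorem~\ref{T3}]
We may suppose that the subgroup $\Gamma$ is torsion free. The variety $\T_g/\Gamma$ and the universal curve over it are aspherical, so a lift gives a continuous section and hence a holomorphic one. By Hubbard~\cite{Hub} and Earle-Kra~\cite{EK}, the universal curve over $\T_g$ has no holomorphic section when $g\ge 3$.
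\end{proof}

For $g\ge4$, Corollary~\ref{C3} is a theorem of Chen-Salter~\cite{CS}, who repaired an argument of Mess. We do not know of an earlier proof for $g=3$. Their theorem and Chen's classification of sections over configuration spaces~\cite{Che} are the closest precedents for Theorem~\ref{T3} that we know. Both use explicit relations in mapping class groups, which are not available for the fundamental group of an eigenform locus.

\section{Proof of Theorems~\ref{T1} and~\ref{T2} - Continuous Point Markings}\label{S:orbit}

In this section we take Theorem~\ref{T3} for granted.

\begin{ass}
$\M$ is the orbit closure of $(X,\omega;P)$ and $B$ is a base over $\M$.
\end{ass}

By Filip~\cite{Fil} and the Riemann existence theorem, $B$ is a smooth quasiprojective variety. The universal cover of $\GL^+(2,\R)$ acts on $B$, and it acts on the family of surfaces over $B$ by affine maps between fibers. A section is equivariant if it commutes with these actions.

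\begin{lemma}\label{L:variation}
If $\M$ is not a closed orbit, then the family with fibers $X_b-P_b$ has variation at least two.
\end{lemma}

\begin{proof}
The variation is at least one because Teichm\"uller discs are immersed. Suppose that it is exactly one. Then a small open subset of $B$ maps submersively onto a complex curve in Teichm\"uller space. Along a fiber of this map the marked Riemann surface $(X_b,P_b)$ is fixed, and all the Beltrami differentials $\ol\omega_b/\omega_b$ span the tangent line to the curve. By the infinitesimal form of Teichm\"uller's uniqueness theorem, this line determines $\omega_b^2$ up to scale. So the fibers have dimension one and $\M$ has dimension two, which means that $\M$ is a closed orbit.
\end{proof}

The next lemma is known. The argument goes back to Earle-Kra~\cite{EK} and was used for Veech surfaces by Shinomiya~\cite{Shin} and for orbit closures by Apisa~\cite{Api20}.

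\begin{lemma}\label{L:equivariant}
Every holomorphic section $s$ over $B$ is equivariant.
\end{lemma}

\begin{proof}
Fix $b\in B$. It suffices to consider the deformations $e^z\omega_b$, for $z\in\C$, and $\operatorname{Re}\omega_b+\tau\operatorname{Im}\omega_b$, for $\tau\in\bH$. Both are holomorphic in period coordinates. Along the first, $s$ is a holomorphic map $\C\to X_b$ and so is constant.

Write $b_\tau$ for the second. Forgetting $P$, the pointed surfaces $(X_{b_\tau},s(b_\tau))$ define a holomorphic map $\bH\to\T_{g,1}$ whose projection to $\T_g$ is an isometric embedding. By Royden's theorem this map does not increase distances. Hence there is a quasiconformal map $X_b\to X_{b_\tau}$ that sends $s(b)$ to $s(b_\tau)$, is homotopic to the affine map, and has no larger dilatation. By Teichm\"uller's uniqueness theorem it is the affine map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
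By Lemma~\ref{L:variation} and Theorem~\ref{T3}, a section that is not cuspidal is homotopic to exactly one holomorphic section $s$. By Lemma~\ref{L:equivariant}, $s$ is equivariant.

Choose a dense invariant Zariski open set $\M^\circ\subseteq\M$ that avoids the self-intersections of the orbit closure and over which $B$ is a finite cover. The pointed surfaces $(X_b,\omega_b;P_b,s(b))$ lying over $\M^\circ$ form a closed invariant subset of the universal curve over $\M^\circ$, with finite fibers. Suppose that $(X_b,\omega_b;P_b)$ has dense orbit and that $s(b)$ is not a zero. Then a nonempty open part of the orbit closure of $(X_b,\omega_b;P_b,s(b))$ lies in this subset. That orbit closure therefore has the same dimension as $\M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} and Corollary~\ref{C1}]
The theorem is the case of the corollary in which $P$ is empty. By Theorem~\ref{T2}, it suffices to consider a holomorphic section $s$. Let $b$ be a point whose surface has dense orbit in $\M$ and suppose that $q=s(b)$ is not a zero.

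Say that a set of $k$ points on $(X_b,\omega_b)$ is generic if marking it raises the dimension of the orbit closure by $k$. Let $P_0$ be a maximal generic subset of $P_b$. Since orbit closures are linear in period coordinates, marking $P_b$ raises the dimension by exactly $|P_0|$. By Theorem~\ref{T2} the same is true of $P_b\cup\{q\}$, so $P_0\cup\{q\}$ is not generic.

By Apisa~\cite[Theorem 1 and Corollary 1]{Api17}, a nongeneric set of nonsingular points on a primitive genus two surface contains a Weierstrass point, a golden point, or a pair of points swapped by the hyperelliptic involution. The generic set $P_0$ contains none of these. So $q$ is a Weierstrass point, a golden point, or the image of a point of $P_0$.

We have shown that one of finitely many closed analytic conditions holds at each point of a dense subset of $B$. Since $B$ is connected, one of them holds identically.
\end{proof}

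\begin{prop}\label{P:Veech}
The orbit of a primitive Veech surface of genus $g\ge2$ has a base with infinitely many homotopy classes of continuous sections. Only finitely many of them contain a section that marks a zero or a periodic point.
\end{prop}

\begin{proof}
Let $\Gamma$ be a finite index subgroup of the affine group that is free of rank $r\ge2$. The nonzero multiples of the one-forms on the fibers of the family over $\bH/\Gamma$ form a base $B$, and $\pi_1(B)\to\Gamma$ is onto. Since $\bH/\Gamma$ is homotopy equivalent to a graph, every lift of $\Gamma$ to $\Mod_{g,1}$ comes from a continuous section over $\bH/\Gamma$, which we pull back to $B$.

Fix one lift. Multiplying the lifts of the generators by arbitrary elements of $\pi_1(X)$ produces other lifts, and their differences from the first realize every cocycle $\Gamma\to H_1(X;\Z)$. Homotopic sections give cohomologous cocycles. The group $H^1(\Gamma;H_1(X;\Z))$ has rank at least $2g(r-1)>0$, which proves the first claim. The second holds because the surface has only finitely many periodic points~\cite{GHS}.
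\end{proof}

\section{Monodromy at Infinity}\label{S:infinity}

It remains to prove Theorem~\ref{T3}. From now on $B$ is any smooth connected quasiprojective variety. Write $B=\ol B-D$, where $\ol B$ is smooth and projective and $D=\bigcup D_i$ is a simple normal crossing divisor. A \emph{meridian} $\gamma_i$ is a small positively oriented loop around $D_i$. The goal of this section is to show that the monodromy of a section around a meridian is a multitwist, i.e. a possibly trivial product of powers of Dehn twists about disjoint curves.

We first recall some facts about mapping class groups. A subgroup is \emph{large} if it contains two pseudo-Anosov elements with disjoint pairs of fixed laminations. (The term in~\cite{MP} and~\cite{DM} is ``sufficiently large''.) The first three facts below can be found in Ivanov~\cite{Iva} and McCarthy-Papadopoulos~\cite{MP}, and the last is due to Grossman~\cite{Gro}.

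\begin{enumerate}
\item[(M1)] A subgroup that is not large is finite, or preserves a nonempty multicurve, or has a finite index subgroup generated by one pseudo-Anosov element. The stabilizer of the pair of laminations of a pseudo-Anosov element is virtually cyclic.
\item[(M2)] Finite index subgroups and infinite normal subgroups of a large group are large. A large group has finite centralizer.
\item[(M3)] There is a torsion free finite index normal subgroup whose elements are \emph{pure}. A pure element fixes each curve of its canonical reduction system and each complementary component, and it acts on each component trivially or as a pseudo-Anosov map. If it has no pseudo-Anosov component then it is a multitwist.
\item[(M4)] Mapping class groups are residually finite.
\end{enumerate}

We also need the following standard properties of holomorphic families.

\begin{lemma}\label{L:families}
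Let $f$ be a holomorphic map from the universal cover $\wt B$ to a Teichm\"uller space, equivariant for a homomorphism $\rho$ from $\pi_1(B)$ to the mapping class group.
\begin{enumerate}
\item[(a)] For every meridian $\gamma$, some positive power of $\rho(\gamma)$ is a multitwist.
\item[(b)] If $f$ is not constant, then the image of $\rho$ is large.
\item[(c)] If $f$ is not constant, then it is the only $\rho$-equivariant holomorphic map.
\end{enumerate}
\end{lemma}

\begin{proof}
A general complete intersection curve in $\ol B$ meets every $D_i$ transversally, and the fundamental group of its intersection with $B$ surjects onto $\pi_1(B)$. So we may suppose that $B$ is a curve. Then (a) and (c) are in Imayoshi-Shiga~\cite{IS}. By Shiga~\cite{Shi}, the monodromy of a nonconstant family is infinite and preserves no multicurve; see also~\cite{McM00}.

By (M1), it remains to rule out that, on a finite cover of $B$, the monodromy group is generated by one pseudo-Anosov element. In that case meridians have trivial monodromy by (a). So $f$ extends to a nonconstant holomorphic map from a closed Riemann surface to the quotient of Teichm\"uller space by $\Z$. This is impossible, since the quotient is K\"ahler and is homotopy equivalent to a circle.
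\end{proof}

Now fix a family over $B$ of variation at least two, with fiber $S$, and a continuous section $s$. Let $\T$ and $\Mod$ be the Teichm\"uller space and mapping class group of $S$. Let $\T'$ and $\Mod'$ be those of $S$ with one additional marked point $x$, and let $\Phi:\T'\to\T$ be the forgetful map. The family and the section give
\[ \rho_0:\pi_1(B)\to\Mod,\qquad \rho:\pi_1(B)\to\Mod',\qquad f:\wt B\to\T, \]
where $\rho$ lifts $\rho_0$ and $f$ is holomorphic and $\rho_0$-equivariant.

\begin{lemma}\label{L:large}
If $s$ is not cuspidal, then the image of $\rho$ is large.
\end{lemma}

\begin{proof}
The image of $\rho_0$ is large by Lemma~\ref{L:families}, so the image of $\rho$ is neither finite nor virtually cyclic. Suppose that it preserves a nonempty multicurve. None of its curves stays essential when $x$ is forgotten, since $\rho_0$ preserves no multicurve. So each of them bounds a disc containing $x$ and exactly one puncture. Two nonisotopic curves of this kind intersect, so there is only one. It singles out a homotopy class of paths from $s(b)$ to a puncture that varies continuously with $b$. Sliding $s(b)$ along the hyperbolic geodesic ray in this class shows that $s$ is cuspidal. The lemma now follows from (M1).
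\end{proof}

By (M3), the second half of the following assumption can be arranged by passing to a finite Galois cover of $B$.

\begin{ass}\label{A:pure}
The group $G=\rho(\pi_1(B))$ is large. The images of $\rho$ and $\rho_0$ are torsion free and consist of pure elements.
\end{ass}

\begin{prop}\label{P:meridian}
For every meridian $\gamma_i$, the mapping class $\rho(\gamma_i)$ is a multitwist.
\end{prop}

The idea of playing finite covers against the Hodge index theorem, which appears in Step 3, is familiar from Nori's work on weak Lefschetz theorems~\cite{Nor}.

\begin{proof}
A general complete intersection surface in $\ol B$ is transverse to $D$ and meets every $D_i$. The family over it has variation two and the same monodromy groups. So we may suppose that $B$ is a surface.

Call $D_i$ \emph{bad} if $\rho(\gamma_i)$ is not a multitwist, and suppose that a bad component exists. If $D_i$ is bad, then $\rho(\gamma_i)$ has a pseudo-Anosov component. Since $\rho_0(\gamma_i)$ is a multitwist by Lemma~\ref{L:families}(a), any such component contains $x$. So there is exactly one. Call it $R_i$, and let $a_i>0$ be the logarithm of the stretch factor of $\rho(\gamma_i)$ on $R_i$. Let $C$ be a connected component of the union of the bad curves, and set
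\[ E=\sum_{D_i\subseteq C}a_iD_i. \]
For each $D_i\subseteq C$ choose a thin tubular neighborhood $U_i$, so that these overlap only in small bidiscs about the crossing points. Let $U$ be their union. We may arrange that $U_i-D$ is a punctured disc bundle over the complement of the crossing points in $D_i$. In particular, $\gamma_i$ is central in $\pi_1(U_i-D)$.

\medskip
\noindent\textbf{Step 1: $E$ is nef and is a multiple of an integral divisor}

Consider a point where $D_i\subseteq C$ crosses another component $D_j$, and base both meridians near that point. Then $\rho(\gamma_i)$ and $\rho(\gamma_j)$ commute, so each preserves the canonical reduction system of the other. A curve that is periodic under $\rho(\gamma_i)$ cannot meet $R_i$ essentially. So if $D_j$ is not bad, then the multitwist $\rho(\gamma_j)$ acts trivially on $R_i$.

If $D_j$ is bad, the same observation shows that $R_i$ lies in one complementary component of the reduction system of $\rho(\gamma_j)$. That component contains $x$, so it is $R_j$. By symmetry $R_i=R_j$. The two pseudo-Anosov maps of this subsurface commute. They therefore have the same unordered pair of laminations, and some nonzero powers of them agree. In particular $a_j/a_i$ is rational. Since $C$ is connected, $E$ is a positive multiple of an integral divisor.

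Because $\gamma_i$ is central, $\pi_1(U_i-D)$ preserves $R_i$ and the projective class of the attracting measured lamination of $\rho(\gamma_i)$. The logarithm of the scaling factor is a homomorphism $\chi_i:\pi_1(U_i-D)\to\R$ with $\chi_i(\gamma_i)=a_i$. At a crossing with $D_j$, we have just seen that $\chi_i(\gamma_j)$ is $\pm a_j$ if $D_j$ is bad and is zero otherwise.

Perturb $D_i$ within $U_i$ to a smooth real surface transverse to $D$, and remove small discs around its intersections with $D$. The boundary of what is left is nullhomologous in $U_i-D$. Applying $\chi_i$ gives
\[ a_i\,(D_i\cdot D_i)+\sum\chi_i(\gamma_j)=0, \]
where the sum runs over the points at which $D_i$ crosses another component $D_j$. It follows that
\[ E\cdot D_i=a_i\,(D_i\cdot D_i)+\sum|\chi_i(\gamma_j)|\ge0. \]
Since $E$ is effective and meets each of its components nonnegatively, it is nef.

\medskip
\noindent\textbf{Step 2: $H=\rho(\pi_1(U-D))$ centralizes an element $t\in\Mod'$ of infinite order}

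Over $U_i-D$, the subsurface $R_i$ and its unordered pair of laminations are well defined on every fiber and are locally constant. By Step 1 they agree on the overlaps. They are therefore preserved by $H$. If the subsurface is proper, let $t$ be the product of the Dehn twists about its boundary curves. If it is the whole surface, then $H$ is infinite, torsion free, and virtually cyclic by (M1). So $H$ is cyclic, and we let $t$ be a generator.

\medskip
\noindent\textbf{Step 3: A lift of $C$ to a finite cover is a fiber of a fibration}

By (M2), the centralizer of $t$ in $G$ has infinite index, so $t$ has three distinct $G$-conjugates. By (M4), they stay distinct in some finite quotient of $\Mod'$. In this quotient the image of $H$ has index at least three in the image of $G$.

Let $B'\to B$ be the corresponding Galois cover, and extend it to a morphism $p:\ol{B'}\to\ol B$ from a smooth projective surface. The preimage of $U-D$ has at least three components. Removing a divisor does not disconnect a connected complex manifold, so $p^{-1}(U)$ also has at least three components. Each of them maps onto $U$. Hence $p^{-1}(C)$ has at least three connected components.

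Let $E_1,E_2,E_3$ be the parts of $p^*E$ supported on three of them. These divisors are nonzero, effective, and pairwise disjoint. Each is nef, because it has the same intersection number as $p^*E$ with every curve in its support. So $E_k^2\ge0$ and $E_k\cdot E_l=0$ for $k\ne l$. By the Hodge index theorem their classes are proportional.

We now use the following theorem of Totaro~\cite[Theorem 2.1]{Tot}. Suppose that three nonzero, connected, pairwise disjoint effective divisors on a smooth complex projective variety have proportional rational cohomology classes. Then they are rational multiples of fibers of a morphism, with connected fibers, onto a smooth curve. After rescaling $E$ we obtain such a morphism $\psi:\ol{B'}\to Y$.

\medskip
\noindent\textbf{Step 4: The variation is at most one}

Let $F$ be a general fiber of $\psi$. Over a Zariski open subset of $Y$, the restriction of $\psi$ to $B'$ is a fiber bundle with connected fibers, and the fundamental group of its total space surjects onto $\pi_1(B')$. So $N=\rho(\pi_1(F\cap B'))$ is normal in the large group $\rho(\pi_1(B'))$ and does not depend on $F$.

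Choose $F$ so close to $E_1$ that it lies in $p^{-1}(U)$. Then $N$ is contained in a conjugate of $H$, so it has infinite centralizer by Step 2. By (M2), $N$ is finite. Thus $\rho_0$ has finite image on $F\cap B'$, and by Lemma~\ref{L:families}(b) the map to moduli space is constant there. This holds for every general fiber, so the variation is at most one. This contradicts our hypothesis.
\end{proof}

\section{Proof of Theorem~\ref{T3} - From Continuous to Holomorphic Sections}\label{S:straighten}

We keep the notation of Section~\ref{S:infinity}. Assumption~\ref{A:pure} remains in force until the proof of Theorem~\ref{T3}.

Give $\T$ and $\T'$ their Weil-Petersson metrics. We use the following facts, for which see Wolpert~\cite{Wol}. These metrics are K\"ahler, negatively curved, and geodesically convex. Their completions $\ol\T$ and $\ol{\T'}$ are CAT(0) spaces, obtained by adding a stratum of nodal surfaces for each multicurve. The Dehn twists about the curves of a multicurve fix its stratum pointwise.

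Let $m=\dim_\C B$. Choose finitely many coordinate unit polydiscs $V_a\subseteq\ol B$, in each of which $D$ is a union of coordinate hyperplanes. Write $V_a(r)$ for the closed concentric polydisc of radius $r$, and suppose that the $V_a(1/4)$ cover $\ol B$. Give $B$ a K\"ahler form $\Omega$ of Poincar\'e type~\cite{CG}. This metric is complete, has finite volume and bounded curvature, and dominates a smooth metric on $\ol B$. On $V_a(r)-D$, for any $r<1$, it is comparable to the product of the hyperbolic metrics on the disc and punctured disc factors of $V_a-D$.

The energy of an equivariant map $u$ defined on $\wt B$ is the integral of $|du|^2$ over $B$. A smooth map is pluriharmonic if it is harmonic on every holomorphic disc. The following theorem combines the rigidity theorem of~\cite{DM} with the existence theorem for harmonic maps in~\cite{DW}.

\begin{thm}[Daskalopoulos-Mese~\cite{DM}, Daskalopoulos-Wentworth~\cite{DW}]\label{T:DM}
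Let $B$ be a complete K\"ahler manifold of finite volume, with Ricci curvature bounded below and finitely generated fundamental group. Let $\rho:\pi_1(B)\to\Mod'$ have large image. If there is a $\rho$-equivariant map $\wt B\to\ol{\T'}$ of finite energy, then there is a $\rho$-equivariant pluriharmonic map $u:\wt B\to\T'$ of finite energy. If moreover $du$ has real rank at least three at some point, then $u$ is holomorphic or antiholomorphic.
\end{thm}

By Proposition~\ref{P:meridian}, the group $\rho(\pi_1(V_a-D))$ is generated by commuting multitwists. Their curves form a single multicurve, so this group fixes a point of $\ol{\T'}$. Equivalently, there is a locally constant $\rho$-equivariant map $y_a$ from the preimage of $V_a-D$ in $\wt B$ to $\ol{\T'}$.

\begin{lemma}\label{L:energy}
There is a $\rho$-equivariant map $\wt B\to\ol{\T'}$ of finite energy.
\end{lemma}

\begin{proof}
Let $\{\lambda_a\}$ be a smooth partition of unity on $\ol B$, with $\lambda_a$ compactly supported in $V_a$. The function $d(y_a,y_{a'})$ descends to a locally constant function on $(V_a\cap V_{a'})-D$. Since $D$ does not disconnect any connected open set, this function extends to a locally constant function on $V_a\cap V_{a'}$. It is therefore bounded on the intersection of the supports of $\lambda_a$ and $\lambda_{a'}$.

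Send each point of $\wt B$ to the barycenter of the points $y_a$ with weights $\lambda_a$. This map is equivariant. In a CAT(0) space the barycenter is $1$-Lipschitz for the Wasserstein distance on measures~\cite{Stu}. So the map is Lipschitz for a smooth metric on $\ol B$, and hence for $\Omega$. Since $\Omega$ has finite volume, the energy is finite.
\end{proof}

Let $u:\wt B\to\T'$ be the pluriharmonic map given by Theorem~\ref{T:DM}, and set $v=\Phi\circ u$. Both $v$ and $f$ are $\rho_0$-equivariant maps to $\T$. To compare them we need bounds at infinity.

\begin{lemma}\label{L:bounded}
The functions $|dv|$, $|df|$, and $d(v,f)$ are bounded on $B$.
\end{lemma}

\begin{proof}
We first bound $u$.

\medskip
\noindent\textbf{Step 1: $h=d(u,y_a)$ is bounded on $V_a(1/2)-D$}

By equivariance $h$ is a function on $V_a-D$. It is continuous and nonnegative, and $|dh|\le|du|$. It is subharmonic on holomorphic discs, because $u$ is harmonic on them and the distance to a point is convex.

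Fix all the coordinates except one, say $z_j$. We claim that on $|z_j|\le1/2$ the function $h$ is at most its maximum on $|z_j|=1/2$. If $\{z_j=0\}$ is not part of $D$, this is the maximum principle. Suppose that it is part of $D$. By Fubini's theorem, for almost every choice of the other coordinates $h$ has finite Dirichlet integral on $0<|z_j|\le1/2$. The mean $\mu(t)$ of $h$ over the circle $|z_j|=e^{-t}$ is then a convex function with square integrable derivative, so it is nonincreasing. Since $h\ge0$, the submean inequality in the coordinate $\log z_j$ shows that $h$ is bounded near $z_j=0$. So the singularity is removable and the maximum principle applies. By continuity the claim holds for every choice of the other coordinates.

Applying the claim to each coordinate in turn bounds $h$ by its maximum on the compact torus $|z_1|=\dots=|z_m|=1/2$.

\medskip
\noindent\textbf{Step 2: $|du|$ is bounded}

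Take a point of $V_a(1/4)-D$ and a coordinate disc or punctured disc $|z_j|<1/2$ through it. Uniformize this by the unit disc, with the origin going to the given point. Then $u$ becomes a harmonic map of the unit disc on which $h$ is uniformly bounded. Nonpositive curvature gives $\Delta h^2\ge2|du|^2$, so the energy on the disc of radius $1/2$ is uniformly bounded. By the Bochner formula $|du|^2$ is subharmonic, so it is uniformly bounded at the origin. This bounds each partial derivative of $u$ in the hyperbolic metric of the corresponding factor. Hence $|du|$ is bounded with respect to $\Omega$.

\medskip
\noindent\textbf{Step 3: The bounds for $v$ and $f$}

The squared Weil-Petersson norm of a quadratic differential $q$ is $\int|q|^2/\sigma$, where $\sigma$ is the hyperbolic area form. Adding a puncture increases $\sigma$. The coderivative of $\Phi$ is the inclusion of quadratic differentials, so it does not increase norms. Thus $\Phi$ is $1$-Lipschitz and extends equivariantly to the completions. By Steps 1 and 2, $|dv|$ is bounded, and $d(v,\Phi(y_a))$ is bounded on $V_a(1/2)-D$.

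The map $f$ is holomorphic, and the Weil-Petersson metric is at most a constant multiple of the Teichm\"uller metric, which is the Kobayashi metric. So $|df|$ is bounded. In particular $f$ is a pluriharmonic map of finite energy, and the argument of Step 1 shows that $d(f,\Phi(y_a))$ is bounded on $V_a(1/2)-D$. The triangle inequality bounds $d(v,f)$.
\end{proof}

\begin{prop}\label{P:holomorphic}
The map $u$ is holomorphic and $\Phi\circ u=f$.
\end{prop}

\begin{proof}
Let $\kappa$ be the Weil-Petersson K\"ahler form on $\T$. The forms $\alpha=f^*\kappa$ and $\beta=v^*\kappa$ descend to $B$, where they are closed and bounded. Let $F:\wt B\times[0,1]\to\T$ be the geodesic homotopy from $v$ to $f$. It is smooth and equivariant. Since the norm of a Jacobi field is convex, Lemma~\ref{L:bounded} shows that $|dF|$ is bounded. Integrating $F^*\kappa$ over $[0,1]$ gives a bounded one-form $\theta$ on $B$ with
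\[ \alpha-\beta=d\theta\qquad\text{and}\qquad \alpha^2-\beta^2=d\bigl(\theta\wedge(\alpha+\beta)\bigr). \]
On a complete manifold, a form of degree one less than the dimension that is integrable along with its exterior derivative satisfies Stokes' theorem~\cite{Gaf}. As $B$ has finite volume, we obtain
\begin{equation}\label{E:stokes}
\int_B\beta^k\wedge\Omega^{m-k}=\int_B\alpha^k\wedge\Omega^{m-k}\qquad\text{for }k=1,2.
\end{equation}
The form $\alpha$ is a semipositive $(1,1)$-form whose generic rank is the variation. So the right side of~\eqref{E:stokes} is positive for both values of $k$.

Taking $k=2$ shows that $\beta^2$ is nonzero somewhere. At such a point $dv$, and hence $du$, has real rank at least four. By Theorem~\ref{T:DM}, $u$ is holomorphic or antiholomorphic. If it were antiholomorphic then $\beta$ would be seminegative, which contradicts the case $k=1$. So $u$ is holomorphic. Now $v$ and $f$ are both holomorphic and $\rho_0$-equivariant, and Lemma~\ref{L:families}(c) gives $v=f$.
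\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $s$ be a continuous section that is not cuspidal. By Lemma~\ref{L:large}, (M2), and (M3), Assumption~\ref{A:pure} holds on the cover given by some finite index normal subgroup $\Gamma$ of $\pi_1(B)$. Proposition~\ref{P:holomorphic} gives a holomorphic lift $u:\wt B\to\T'$ of $f$ that is equivariant under $\Gamma$. For any $\gamma\in\pi_1(B)$, the map $\rho(\gamma)^{-1}\circ u\circ\gamma$ is also holomorphic and equivariant under $\Gamma$. By Lemma~\ref{L:families}(c) it equals $u$. So $u$ is equivariant under all of $\pi_1(B)$.

By Bers~\cite{Ber}, $\Phi:\T'\to\T$ is the fiberwise universal cover of the universal family over $\T$. So $\rho$-equivariant lifts of $f$ are the sections of a disc bundle over $B$ that covers the given family. The section $s$ comes from one such lift and $u$ is another. Any two sections of a disc bundle are homotopic. Hence $u$ defines a holomorphic section that is homotopic to $s$.

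Finally, every holomorphic section homotopic to $s$ comes from a $\rho$-equivariant holomorphic lift of $f$. By Lemma~\ref{L:families}(c) there is only one.
\end{proof}

\end{document}
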